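\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ren}{\mathbb{R}^N}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\par\noindent{\sc Proof.}}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{Initial traces and the Global Harnack Principle for arbitrary solutions of anisotropic nonlinear diffusion}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study all continuous nonnegative solutions of $u_t=\sum_i(u^{m_i})_{x_ix_i}$ in $\ren\times(0,T)$, with no condition on their mass, growth or initial behaviour. The exponents may be fast, linear, slow or mixed, in the whole range where the self-similar exponents are positive.

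Every solution has an initial trace $\mu$, and it is bounded above and below at every point by one explicit nonlinear potential of $\mu$. The constants depend only on the exponents. This Global Harnack Principle identifies exactly which measures are initial traces, and it gives the life span up to a constant factor.

We then prove that the trace determines the solution if all $m_i\le1$ or all $m_i\ge1$. In particular, the solutions of the Anisotropic Fast Diffusion Equation are in bijection with the nonnegative Radon measures. When fast and slow directions coexist, we prove uniqueness under a restriction on the growth of the datum along the fast variables.
\end{abstract}

\section{Introduction}

By Widder's theorem, the nonnegative solutions of the heat equation in a strip are the Gauss integrals of measures. The corresponding classification for the porous medium and fast diffusion equations, $u_t=\Delta u^m$, is one of the foundations of nonlinear diffusion theory. Here we take up the same problem for the anisotropic equation
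\begin{equation}\label{eq}
u_t=\sum_{i=1}^N(u^{m_i})_{x_ix_i}\qquad\text{in } S_T:=\ren\times(0,T),
\end{equation}
with $m_i>0$. A \emph{solution} is a continuous nonnegative function that satisfies \eqref{eq} in the sense of distributions. A Radon measure $\mu\ge0$ is its \emph{trace} if $\int u(t)\vp\,dx\to\int\vp\,d\mu$ as $t\to0$ for every $\vp\in C_c(\ren)$.

Let $\overline m$ be the mean of the exponents. Our standing assumptions are

\medskip
\noindent\qquad (H1)\qquad $\overline m>m_c:=1-2/N$,

\smallskip
\noindent\qquad (H2)\qquad $m_i<\overline m+2/N$\quad for all $i$.
\medskip

\noindent We call the direction $i$ fast, linear or slow according as $m_i<1$, $m_i=1$ or $m_i>1$, and we split $x=(x',x'',x''')$ in that order. Any of the three groups may be empty. Without slow directions, (H2) follows from (H1).

Feo, V\'azquez and Volzone developed the theory of integrable data in the fast, slow and mixed regimes \cite{FVV1,FVV2,FVV3}. In the fast regime, V\'azquez \cite{V} showed that the Very Singular Solution (VSS) is comparable to $\min_i(t/x_i^2)^{1/(1-m_i)}$. From this partition formula he deduced a Global Harnack Principle (GHP): an integrable solution whose initial tail lies below a VSS is comparable to the fundamental solution, with constants that depend on the datum. Among the further problems listed in \cite{V} are the theory of locally finite data and universal bounds for $u_t$.

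\medskip
\noindent{\bf Brief outline.} Our first main result, Theorem \ref{GHP}, is a GHP with no hypothesis on the solution. Every solution has a trace $\mu$ and satisfies
\[
c\,\W_\mu(x,ct)\le u(x,t)\le C\,\W_\mu(x,Ct)\qquad\text{in all of } S_T,
\]
where $\W_\mu$ is the potential defined in \eqref{W} and $c,C$ depend only on the exponents. Theorem \ref{exist} deduces from it a necessary and sufficient condition for a measure to be a trace.

Our second main result, Theorem \ref{unique}, is uniqueness. It is unconditional if all $m_i\le1$ or all $m_i\ge1$, so the classification of solutions is complete in those cases. If there are both fast and slow directions, we need a growth restriction on $\mu$, which every uniformly locally finite measure satisfies. We do not know whether it can be removed.

Sections \ref{sec.pre} and \ref{sec.mass} contain local tools, Section \ref{sec.har} a Harnack inequality, and Section \ref{sec.inf} a comparison principle and a barrier. The main theorems are proved in Sections \ref{sec.ghp} and \ref{sec.uni}, and applied in Section \ref{sec.con}. Earlier work is discussed in Section \ref{sec.hist}. The proofs rely only on the classical theory of uniformly parabolic equations.

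\subsection{Scaling and intrinsic boxes}

We use the self-similar exponents of \cite{FVV2}:
\[
\nu_i=\frac{m_i-1}2,\quad \beta=1+\sum_i\nu_i,\quad \alpha=\frac N{2\beta},\quad
\sigma_i=\frac1N+\frac{\overline m-m_i}2,\quad a_i=\alpha\sigma_i .
\]
Then $\sum\sigma_i=1$ and $2a_i+2\alpha\nu_i=1$. Conditions (H1) and (H2) say that $\alpha$ and all $a_i$ are positive. We also put $\gamma_-=\sum_{\rm fast}|\nu_i|$ and $\gamma_+=\sum_{\rm slow}\nu_i$, so that $\beta=1-\gamma_-+\gamma_+$. We have
\begin{equation}\label{gam}
\gamma_-<1 .
\end{equation}
This is (H1) if there are no slow directions. Otherwise $2\gamma_-\le\sum_i(\max_jm_j-m_i)<2$ by (H2).

A mass $H^\beta$ released at a point is expected to have height $Ht^{-\alpha}$ at time $t$, and to occupy the box
\[
B(x,H,t)=\{y:\ |y_i-x_i|<\ell_i(H,t)\ \ \forall i\},\qquad \ell_i(H,t)=H^{\nu_i}t^{a_i}.
\]
The transformation
\begin{equation}\label{scal}
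\tilde u(x,t)=H^{-1}\theta^\alpha\,u\big((y_i+\ell_i(H,\theta)x_i)_i,\ s+\theta t\big)
\end{equation}
maps solutions to solutions and divides masses by $H^\beta$. ``Rescaling'' always refers to \eqref{scal}. We write $I_r=(-r,r)^N$. Unless otherwise stated, $c$ and $C$ are positive constants that depend only on $N$ and the $m_i$.

\subsection{The potential of a measure}

For $0<h\le H$, the distance at which the height $Ht^{-\alpha}$ drops to $ht^{-\alpha}$ will be measured by
\[
d_i(h,H,t)=\begin{cases}
\ell_i(h,t)&\text{if } m_i<1,\\
\sqrt{t\,(1+\log(H/h))}&\text{if } m_i=1,\\
\ell_i(H,t)&\text{if } m_i>1.
\end{cases}
\]
This quantity is nonincreasing in $h$, nondecreasing in $H$, proportional to $t^{a_i}$, and not smaller than $\ell_i(h,t)$ or $\ell_i(H,t)$. It scales like $\ell_i$ under \eqref{scal}. Since $a_i>0$, a constant factor in any of these lengths can be absorbed by multiplying $t$ by a constant.

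Let $\mu\ge0$ be a Radon measure. We say that $h>0$ is \emph{reached} at $(x,t)$ if there are $H\ge h$ and $y\in\ren$ with
\[
\mu(B(y,H,t))\ge H^\beta\qquad\text{and}\qquad |x_i-y_i|\le d_i(h,H,t)\ \text{ for all } i.
\]
With $\sup\emptyset=0$, we define
\begin{equation}\label{W}
\W_\mu(x,t)=t^{-\alpha}\sup\{h:\ h\text{ is reached at }(x,t)\}\in[0,\infty].
\end{equation}
The function $t^\alpha\W_\mu$ is nondecreasing in $t$ and in $\mu$.

\section{Preliminaries on continuous solutions}\label{sec.pre}

We use the following classical facts \cite{LSU,Li}. Linear uniformly parabolic equations in divergence form obey the interior H\"older estimate and the weak Harnack inequality. Those in nondivergence form with continuous coefficients are solvable in $W^{2,1}_p$ on smooth cylinders. For data lying between two positive constants, \eqref{eq} is classically solvable, obeys the comparison principle, and has interior estimates of all orders. We write $\kappa_i(s)=m_is^{m_i-1}$.

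\begin{lemma}\label{kato}
A solution $u$ is smooth in $\{u>0\}$. Let $v$ be a solution or a smooth positive supersolution, and put $w=(u-v)_+$, $g_i=(u^{m_i}-v^{m_i})_+$. Then
\begin{equation}\label{D}
\D:=\sum_i\partial_{ii}g_i-\partial_tw
\end{equation}
is a nonnegative measure.
\end{lemma}

\begin{proof}
Take a round cylinder with closure in $\{u>0\}$, and let $\hat u$ be the classical solution with the same parabolic boundary values. The difference $e=u-\hat u$ solves $e_t=\sum\partial_{ii}(A_ie)$ with continuous positive $A_i$. Given a test function $f$, solve $\vp_t+\sum A_i\partial_{ii}\vp=f$ in $W^{2,1}_p$, $p>N+2$, with zero lateral and final values. Then $\nabla\vp$ is bounded. Test the equation for $e$ with $\vp$, cut off in a lateral layer of width $\ve$. The error is at most a constant times the supremum of $|e|$ in the layer, and so it tends to $0$. Hence $\iint ef=0$ and $u=\hat u$.

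Next let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,\ve]$ and $\chi=1$ on $[2\ve,\infty)$. Put $\Psi_0(s)=\int_0^s\chi$ and $\Psi_i(s)=\int_0^s\chi\kappa_i$. All the functions $\Psi_i(u)$ are smooth, and
\[
n_u:=\sum_i\partial_{ii}\Psi_i(u)-\partial_t\Psi_0(u)=\chi'(u)\sum_i\kappa_i(u)u_{x_i}^2\ge0 .
\]
As $\ve\to0$, $n_u$ tends to $0$ in distributions, and hence in $L^1_{\rm loc}$. The same holds for $n_v$ if $v$ is a solution. If $v$ is a positive supersolution, then $n_v\le0$ locally for small $\ve$. The smooth functions $f_i=\Psi_i(u)-\Psi_i(v)$, $0\le i\le N$, have the same positivity set, and $\partial_{ii}(f_i)_+\ge1_{\{f_i>0\}}\partial_{ii}f_i$. Thus $\partial_t(f_0)_+\le\sum_{i\ge1}\partial_{ii}(f_i)_++(n_v)_+$. Let $\ve\to0$.
\end{proof}

\begin{lemma}\label{equi}
Put $Q_r=I_r\times(-r^2,0)$. Given $L,\delta>0$, there is $r>0$ such that every solution with $u\le L$ in $Q_1$ has oscillation at most $\delta$ in $Q_r$. Hence locally bounded families of solutions are locally equicontinuous.
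\end{lemma}

\begin{proof}
In this proof constants also depend on $L$ and $\delta$. Let $k_n=\frac\delta4(1+2^{-n})$, $r_n=\frac12(1+2^{-n})$ and $Y_n=|\{u<k_n\}\cap Q_{r_n}|$. Define $E$ and $E_i$, vanishing on $[k_n,\infty)$, by $E'(s)=-(k_n-\max(s,\delta/4))_+$ and $E_i'=\kappa_iE'$. The identity
\[
\partial_tE(u)-\sum_i\partial_{ii}E_i(u)=-E''(u)\sum_i\kappa_i(u)u_{x_i}^2
\]
holds in $\{u>0\}$ by the chain rule, and in $\{u<\delta/4\}$ it is a multiple of \eqref{eq}. So it holds everywhere.

Put $z=-E'(u)$ and note that $E(u)\ge z^2/2$. Testing with the square of a cutoff $\zeta_n$ between $Q_{r_{n+1}}$ and $Q_{r_n}$ gives
\[
\sup_t\int(z\zeta_n)^2+\iint|\nabla(z\zeta_n)|^2\le C4^nY_n .
\]
Since $z\ge k_n-k_{n+1}$ where $u<k_{n+1}$, the parabolic Sobolev inequality yields $Y_{n+1}\le C^{n+1}Y_n^{1+2/N}$. So there is $\eta>0$ such that $Y_0\le\eta$ implies $u\ge\delta/4$ in $Q_{1/2}$. In that case the H\"older estimate ends the proof.

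Now suppose that $Y_0>\eta$ and $S:=\sup_{Q_1}u\ge\delta$. The function $S-\max(u,\delta/2)$ is a nonnegative supersolution of the linear divergence equation with coefficients $\kappa_i(\max(u,\delta/2))$. It is at least $\delta/2$ on a set of measure $\eta$. The weak Harnack inequality gives $u\le S-c$ in some $Q_c$. We dilate $Q_c$ to $Q_1$ and repeat. After a bounded number of steps, either the first case occurs or $\sup u<\delta$.
\end{proof}

A function is called SSNI if it is even in each $x_i$ and nonincreasing in each $|x_i|$.

\begin{lemma}\label{zf}
Let $0\le f\in C_c^\infty(\ren)$. There is a bounded solution $z_f$ in $S_\infty$ with trace $f$ and $\int z_f(t)\le\int f$. It is SSNI if $f$ is, and its construction commutes with rescaling. If $u$ is any solution in $S_T$ and $f\le u(\cdot,s)$, then $z_f(\cdot,t)\le u(\cdot,s+t)$.
\end{lemma}

\begin{proof}
Let $z_\ve$ be the bounded classical solution with datum $f+\ve$. Then $\int(z_\ve-\ve)=\int f$. If $f$ is SSNI, then $z_\ve$ is even by uniqueness, and $\partial_iz_\ve\le0$ in $\{x_i>0\}$ by the maximum principle. The decreasing limit $z_f=\lim_{\ve\to0}z_\ve$ is a solution by Lemma \ref{equi}, and it has trace $f$.

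The function $w(t)=(z_f(t)-u(s+t))_+$ tends to $0$ locally uniformly as $t\to0$, because $z_f\le z_\ve$ for every $\ve$. Testing \eqref{D} with a cutoff $\zeta_R$ of $B(0,1,R)$ gives
\[
\int w(t)\zeta_R\le C\sum_iR^{-2a_i}\int_0^t\!\!\int_{B(0,1,R)}z_f^{m_i}.
\]
The inner integral is bounded if $m_i\ge1$. If $m_i<1$ it is $O(R^{\alpha(1-m_i)})=O(R^{2a_i-1})$ by H\"older's inequality. Let $R\to\infty$.
\end{proof}

\section{Local mass estimates}\label{sec.mass}

The Herrero--Pierre estimate extends to all directions once $t^\alpha u$ is bounded. Since $\alpha(m_i-1)<1$, we can fix $q_i\in(0,1)$ with $0\le m_i-q_i<1/\alpha$. Put
\[
q=\max_iq_i,\qquad p=\max_i(m_i-q_i),\qquad \ve_0=1-\alpha p>0 .
\]
Fix $\zeta\in C_c^\infty(I_1)$ with $0\le\zeta\le1$, $\zeta=1$ on $I_{1/2}$ and $|\partial_{ii}\zeta|\le C\zeta^q$. A high power of any cutoff will do. In the notation of Lemma \ref{kato},
\begin{equation}\label{g}
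g_i\le w^{m_i}\ \text{ if } m_i\le1,\qquad g_i\le m_iu^{m_i-1}w\ \text{ if } m_i>1 .
\end{equation}

\begin{lemma}\label{mass}
Let $u,v,w$ be as in Lemma \ref{kato}. Suppose that $u\le Lt^{-\alpha}$ in $I_1\times(0,t_0]$, where $t_0\le1\le L$. Then $X(t)=1+\int w(t)\zeta$ satisfies, for $0<s<t\le t_0$,
\[
\int g_i(t)\zeta^q\le CL^pt^{\ve_0-1}X(t)^q,\qquad X(t)^{1-q}-X(s)^{1-q}\le CL^pt^{\ve_0}.
\]
If $v=0$, the second inequality holds with an absolute value on the left.
\end{lemma}

\begin{proof}
By \eqref{g} and $w\le u$, we have $g_i\zeta^q\le Cu^{m_i-q_i}(w\zeta)^{q_i}$. H\"older's inequality gives the first bound. By \eqref{D}, $X'\le\sum\int g_i\partial_{ii}\zeta$, with equality if $v=0$. Integrate.
\end{proof}

Call a family of solutions in $S_T$ \emph{tame} if $t^\alpha u$ is uniformly bounded on $K\times(0,T']$ for every compact $K$ and every $T'<T$.

\begin{corollary}\label{tame}
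A tame solution has a trace. Its mass on compact sets stays bounded, and the $u^{m_i}$ are locally integrable, up to $t=0$. If the traces of a tame sequence converge vaguely to $\mu$, then a subsequence converges locally uniformly to a solution with trace $\mu$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{mass} with $v=0$ on translates of $I_1$. This bounds the local mass and gives $\int_0^t\int_Ku^{m_i}=O(t^{\ve_0})$. Hence $|\int(u(t)-u(s))\vp|\le C_\vp t^{\ve_0}$ for $s<t$ and $\vp\in C_c^\infty$, uniformly over a tame family. Conclude with Lemma \ref{equi}.
\end{proof}

The next lemma converts a pointwise value into mass.

\begin{lemma}\label{conc}
There is a constant $M_0>0$ with the following property. Let $u$ be a solution in $S_T$, $T>1$, with $u(0,1)\ge1$. Then there are $y\in I_{1/2}$, $s\in[1/2,1]$ and an SSNI function $0\le f\in C_c^\infty(I_{1/2})$ of mass $M_0$ such that $f(\cdot-y)\le u(\cdot,s)$.
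\end{lemma}

\begin{proof}
To a point $(y,s)$ with $\lambda=u(y,s)\ge1$ attach the cylinder
\[
P=\{(x,t):\ |x_i-y_i|\le r\lambda^{-\sigma_i}\ \forall i,\ \ 0\le s-t\le r^2\lambda^{-1/\alpha}\}.
\]
Start at $(0,1)$. If $u>2\lambda$ at some point of $P$, move to that point and repeat. At the $j$-th step $\lambda\ge2^j$. Since $\sigma_i>0$, we can fix $r$ so small that all the cylinders stay in $I_{1/4}\times[1/2,1]$. As $u$ is bounded there, the process stops at a point with $u\le2\lambda$ in $P$.

Rescaling with $\theta=r^2\lambda^{-1/\alpha}$ and $H=\lambda\theta^\alpha$ maps $P$ to $\overline{Q}_1$ and divides $u$ by $\lambda$. By Lemma \ref{equi}, $u(\cdot,s)\ge\lambda/2$ on the box $\{|x_i-y_i|<c\lambda^{-\sigma_i}\}$. This box has volume $(2c)^N/\lambda$, which gives $f$.
\end{proof}

In scale-invariant form, the lemma shows that
\begin{equation}\label{ptm}
u(x,t)\ge Ht^{-\alpha}\quad\Longrightarrow\quad \int_{B(x,H,t)}u(s)\ge M_0H^\beta\ \text{ for some } s\in[t/2,t].
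\end{equation}
In particular we recover the smoothing effect
\begin{equation}\label{smooth}
z_f(x,t)\le C\,\|f\|_1^{1/\beta}\,t^{-\alpha}.
\end{equation}

\section{The Harnack inequality and the initial trace}\label{sec.har}

\begin{theorem}\label{harnack}
Let $u$ be a solution in $S_T$, let $(y,s)\in S_T$ and $H,\theta>0$. Assume one of the conditions
\[
{\rm(a)}\ \ \theta\le s\ \text{ and }\ u(y,s)\ge H\theta^{-\alpha};\qquad\quad
{\rm(b)}\ \ \int_{B(y,H,\theta)}u(s)\ge\tfrac12H^\beta .
\]
Then $u(x,s+t)\ge c\,h\,t^{-\alpha}$ whenever $C\theta\le t<T-s$, $0<h\le H$, and $|x_i-y_i|\le d_i(h,H,ct)$ for all $i$.
\end{theorem}

\begin{proof}
(i) \emph{Compactly supported data.} Let $0\le f\in C_c^\infty(I_{1/2})$ have mass $M>0$. By \eqref{smooth} and Lemma \ref{mass} there is $t_M\in(0,1)$, independent of $f$, with $\int z_f(t_M)\zeta\ge M/2$. Hence
\begin{equation}\label{pt}
z_f(\xi,t_M)\ge2^{-N-1}M\qquad\text{for some }\xi\in I_1 .
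\end{equation}
If $f$ is SSNI we may take $\xi=0$. Then \eqref{smooth} and Lemma \ref{equi} give $z_f(\cdot,t_M)\ge c_M$ on $I_{c_M}$. Rescaling with $H=1$ and $\theta=t/t_M\ge1$ preserves the mass of $f$ and shrinks its support. So, for SSNI $f$ and a smaller $c_M$,
\begin{equation}\label{ssni}
z_f(\cdot,t)\ge c_Mt^{-\alpha}\quad\text{in } B(0,1,c_Mt),\qquad t\ge1 .
\end{equation}

(ii) \emph{The core.} We claim that
\begin{equation}\label{core}
u(\cdot,s+t)\ge cHt^{-\alpha}\quad\text{in } B(y,H,ct),\qquad C\theta\le t<T-s .
\end{equation}
In case (a), rescale to $y=0$ and $H=\theta=s=1$. Lemmas \ref{conc} and \ref{zf} place below $u$ a translate of a solution that satisfies \eqref{ssni} with $M=M_0$. The translation in space and time is bounded, so it is absorbed for $t\ge C$.

In case (b), rescale so that $y=0$, $H=1$, and $\theta$ is a fixed constant with $B(0,1,\theta)\subset I_{1/2}$. Choose $f\le u(s)$ as in (i), of mass $1/4$. By \eqref{pt} and Lemma \ref{zf}, $u(\xi,s+t_{1/4})\ge c$ for some $\xi\in I_1$. Apply case (a) at this point.

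(iii) \emph{The tails.} Use case (a) of \eqref{core} with $\theta=\tau/C$ and $H=\lambda\theta^\alpha$. It gives a constant $c_1\in(0,1/2)$ such that, if $u(\xi,s')\ge\lambda$ and $0<\tau\le s'$, then
\begin{equation}\label{step}
u(\xi',s'+\tau)\ge c_1\lambda\qquad\text{when } |\xi'_i-\xi_i|\le c_1\lambda^{\nu_i}\sqrt\tau\ \ \forall i .
\end{equation}
Rescale to $t=3$. We pass from $y$ to $x$ in three stages of unit duration.

First, \eqref{core} moves the slow coordinates to those of $x$, at a level $cH$. Second, we apply \eqref{step} $n$ times with $\tau=1/n$, where $n=1+\lfloor\log(H/h)/\log(1/c_1)\rfloor$. This moves each linear coordinate by any amount up to $c_1\sqrt n\ge c\sqrt{1+\log(H/h)}$, and it ends at a level $cHc_1^n\ge cc_1h$. Third, one application of \eqref{step} with $\tau=1$ and $\lambda=cc_1h$ moves each fast coordinate by any amount up to $c\,h^{\nu_i}$.
\end{proof}

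\begin{corollary}\label{growth}
Let $0<T'<T''<T$. There is $C_*\ge1$, depending only on $T'$, $T''$ and the exponents, such that every solution in $S_T$ satisfies
\[
t^\alpha u(x,t)\le C_*\Big[\big(1+u((x',0,0),T'')\big)e^{C_*|x''|^2}+\sum_{j\ {\rm slow}}|x_j|^{1/\nu_j}\Big],\qquad 0<t\le T' .
\]
In particular, every solution is tame and has a trace.
\end{corollary}

\begin{proof}
With the constants of Theorem \ref{harnack}, put $\theta=\min\{t,(T''-T')/C\}$, which is comparable to $t$. Put also $H=\theta^\alpha u(x,t)$ and $h=c^{-1}(T'')^\alpha(1+u((x',0,0),T''))$. If $H\le h$ we are done. Otherwise (a) holds at $(x,t)$, while the lower bound of the theorem fails at $((x',0,0),T'')$. Hence $|x_i|>d_i(h,H,c(T''-T'))$ for some linear or slow $i$. Solve this inequality for $H$.
\end{proof}

\section{Comparison at infinity and an explicit barrier}\label{sec.inf}

Put $\|x'\|=\max_{i\ \rm fast}|x_i|^{2/(1-m_i)}$. We say that a function $F\ge0$ on $\ren$ satisfies (G) if
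\begin{equation}\tag{G}
F(x',0,0)^{\gamma_+}=o\big(\|x'\|^{1-\gamma_-}\big)\qquad\text{as }|x'|\to\infty .
\end{equation}
The condition is void if there are no fast directions. By \eqref{gam}, it holds automatically if there are no slow ones.

\begin{lemma}\label{PL}
Let $u$ be a solution in $S_T$ and $0\le t_1<t_2<T$. Let $v:\ren\times(t_1,t_2]\to[0,\infty]$ be continuous, with $w=(u-v)_+\to0$ in $L^1_{\rm loc}(\ren)$ as $t\downarrow t_1$. Then $u\le v$ in each of the following cases.

{\rm(i)} $v$ is a solution, and $u(\cdot,t)$ satisfies {\rm(G)} for every $t$.

{\rm(ii)} $v$ is a smooth positive supersolution in $\{v<\infty\}$, and $x'$ is bounded on that set.
\end{lemma}

\begin{proof}
Lemma \ref{kato} applies, since $w=g_i=0$ near points where $v=\infty$. Take $C_*$ from Corollary \ref{growth} with $T'=t_2$. Let $k$ be large in terms of the exponents, and put $b_0=kC_*$. By iteration we may assume that $t_2-t_1\le1/(16b_0)$. The solution of $b'=8b^2$, $b(t_1)=b_0$, then stays in $[b_0,2b_0]$. For $R\ge1$ set
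\[
\Lambda=1+\max_{\|x'\|\le R}u((x',0,0),T''),\qquad
G=e^{b(t)|x''|^2}+\sum_{j\ \rm slow}\big(|x_j|^{1/\nu_j}/\Lambda\big)^k .
\]
Below, $C$ may depend on $k$, $T'$ and $T''$, but not on $R$. We have
\begin{equation}\label{uG}
t^\alpha u\le C\Lambda G^{1/k}\ \text{ for }\|x'\|\le R,\qquad \int G^{-1/2}\,dx''dx'''\le C\Lambda^{\gamma_+}.
\end{equation}
Let $\eta(x')$ be a rescaled fixed cutoff of the box $\{\|x'\|\le R\}$, with $|\partial_{ii}\eta|\le CR^{m_i-1}\eta^{m_i}$. If there are no fast directions, let $\eta=1$. We test \eqref{D} with $\eta\vp$, where $\vp=1/G$. For $t>t_1$ this is justified by \eqref{uG}, since $|\nabla\vp|\le C(1+|x''|)\vp$ and $k$ is large.

In the linear directions, $G$ is convex in each variable and $b'=8b^2$, so $\vp_t+\Delta_{x''}\vp\le0$.

In a slow direction, $|x_j|\le(\Lambda G^{1/k})^{\nu_j}$, and so
\[
\partial_{jj}\vp\le2G_{x_j}^2/G^3\le C(\Lambda G^{1/k})^{-2\nu_j}\vp .
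\]
By \eqref{g} and \eqref{uG}, $g_j\partial_{jj}\vp\le Ct^{2a_j-1}w\vp$ on the support of $\eta$.

In a fast direction, \eqref{g} and Young's inequality give $g_i|\partial_{ii}\eta|\le C(w\eta+1/R)$ on the box, whose volume is $CR^{\gamma_-}$.

Altogether, $Z(t)=\int w\eta\vp$ satisfies
\begin{equation}\label{gron}
Z'\le C\Big(1+\sum_jt^{2a_j-1}\Big)Z+CR^{\gamma_--1}\Lambda^{\gamma_+}.
\end{equation}
In case (i), the last term tends to $0$ as $R\to\infty$. In case (ii) it is absent for large $R$, because $\eta=1$ on the support of $w$.

It remains to check that $Z(t)\to0$ as $t\downarrow t_1$, for fixed $R$. If $t_1>0$, this follows from \eqref{uG}. If $t_1=0$, tile the support of $\eta$ by cubes $I=\xi+I_{1/2}$, and let $G_I=\inf_IG(\cdot,0)$. Corollary \ref{growth} gives $t^\alpha u\le C_RG_I^{2/k}$ on $\xi+I_1$. For large $k$ and small $t$, Lemma \ref{mass} then gives $\int_Iw(t)\le C_RG_I^{1/2}$. Thus $\int_Iw\vp\le C_RG_I^{-1/2}$, which is summable over the cubes, and dominated convergence applies.

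The coefficient in \eqref{gron} is integrable, and $\vp$ is locally bounded below independently of $R$. Apply Gronwall's lemma and let $R\to\infty$.
\end{proof}

We next trace a value of $u$ back to half its time, by means of a supersolution whose level sets are ellipsoids.

\begin{lemma}\label{back}
There is $c_0\in(0,1)$ with the following property. If a solution in $S_T$ satisfies $u(x,t)\ge Ht^{-\alpha}>0$, then there is $y\in\ren$ with
\[
H':=(t/2)^\alpha u(y,t/2)\ge c_0H,\qquad |x_i-y_i|\le C\,d_i(c_0H,H',t)\ \ \forall i .
\]
\end{lemma}

\begin{proof}
Rescale to $x=0$ and $H=t=1$. Let $m_*=\max_i|m_i-1|$ and $b_1=1/(1+Nm_*)$. For $1/2\le t\le1$ and $v>v_0(t)$ put
\[
b(t)=\frac{b_1}{2-t},\qquad v_0(t)=\frac12(2-t)^{-Nb_1/2},\qquad
L_i(v,t)=\frac4{b(t)}\int_{v_0(t)}^v\frac{\kappa_i(s)}s\,ds ,
\]
and $F(x,v,t)=\sum_ix_i^2/L_i(v,t)$. For $x\ne0$, $F$ decreases in $v$ from $+\infty$. Define $V(x,t)$ by $F(x,V,t)=1$, with $V=\infty$ if there is no root, and $V(0,t)=v_0(t)$.

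Then $V$ is continuous with values in $(0,\infty]$. It is smooth where it is finite, by the implicit function theorem. Near $x=0$ one applies that theorem to $v-v_0=\sum x_i^2(v-v_0)/L_i$. Since $L_i$ is bounded for fast $i$, the variable $x'$ is bounded on $\{V<\infty\}$.

We check that $V$ is a supersolution. By continuity we may assume $x\ne0$. Put $D=-F_v>0$ and $J_i=\kappa_i(v)F_{x_i}/D$, regarded as functions of $(x,v,t)$. On the graph $v=V$ we have $V_t=F_t/D$ and $\partial_iV^{m_i}=J_i$. The choice of $L_i$ gives $\sum_iJ_iF_{x_i}=bv$ identically. Differentiation in $v$ yields $\sum_iF_{x_i}\partial_vJ_i=b+\sum_iJ_iD_{x_i}$. Therefore
\[
D\sum_i\partial_{ii}V^{m_i}=\sum_i\big(D\,\partial_{x_i}J_i+F_{x_i}\partial_vJ_i\big)
=b+\sum_i\partial_{x_i}(DJ_i)=b+\sum_i\frac{2\kappa_i}{L_i}.
\]
Let $r=\log(V/v_0)$. The quotients of $V^{m_i-1}$ and of $v_0^{m_i-1}$ by $\int_{v_0}^Vs^{m_i-2}ds$ both differ from $1/r$ by at most $m_*$, because $|s/(e^s-1)-1|\le|s|$. Using $F=1$, $b'/b=b/b_1$ and $v_0'/v_0=Nb/2$, we obtain
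\[
DV_t\ge\min_i(-\partial_t\log L_i)\ge\frac b{b_1}+\frac{Nb}2\Big(\frac1r-m_*\Big)
=b+\frac{Nb}2\Big(\frac1r+m_*\Big)\ge D\sum_i\partial_{ii}V^{m_i}.
\]

Since $u(0,1)\ge1>V(0,1)$, Lemma \ref{PL}(ii) gives a point $y$ with $u(y,1/2)>V(y,1/2)$. Take $c_0=2^{-\alpha}v_0(1/2)$. Then $H'>c_0$, and
\[
y_i^2\le L_i(2^\alpha H',1/2)\le C\int_{c_0}^{H'}s^{m_i-2}\,ds\le C\,d_i(c_0,H',1)^2 .
\]
\end{proof}

\section{The Global Harnack Principle and optimal existence}\label{sec.ghp}

\begin{theorem}\label{GHP}
Assume {\rm(H1)} and {\rm(H2)}. Every solution $u$ in $S_T$ has a trace $\mu$, and
\begin{equation}\label{ghp}
c\,\W_\mu(x,ct)\le u(x,t)\le C\,\W_\mu(x,Ct)\qquad\text{for all }(x,t)\in S_T .
\end{equation}
The constants depend only on $N$ and $m_1,\dots,m_N$.
\end{theorem}

The trace exists by Corollary \ref{growth}. We prove the two bounds separately.

\medskip
\noindent{\sc Lower bound.} With the constants of Theorem \ref{harnack}, let $\theta=\min(c,1/C)\,t$. Let $h$ be reached at $(x,\theta)$ by means of $H$ and $y$. Since $B(y,H,\theta)$ is open, condition (b) holds for all small $s$. Thus $u(x,s+t)\ge cht^{-\alpha}$. Let $s\to0$ and take the supremum in $h$.

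\medskip
\noindent{\sc Upper bound.} We follow the value $u(x,t)$ backwards in time until we meet enough initial mass.

(i) \emph{An alternative.} Let $H=t^\alpha u(x,t)>0$. We claim that either
\begin{equation}\label{alt1}
\mu(B(x,H,Ct))\ge cH^\beta,
\end{equation}
or there is a point $(\tilde x,\tilde t)$ with
\begin{equation}\label{alt2}
\tilde t\le t/2,\qquad \tilde H:=\tilde t^{\,\alpha}u(\tilde x,\tilde t)\ge2H,\qquad |\tilde x_i-x_i|\le C\,d_i(H,\tilde H,t)\ \ \forall i .
\end{equation}
Put $L=2/c_0$. Rescale to $x=0$, $H=1$ and $t=t_0$, where $t_0$ is a small constant with $B(0,1,t_0)\subset I_{1/2}$.

Suppose first that $u(y,s)\le Ls^{-\alpha}$ in $I_1\times(0,t_0]$. By \eqref{ptm}, $\int u(s)\zeta\ge M_0$ for some $s\le t_0$. If $t_0$ is small enough, Lemma \ref{mass} gives $\mu(I_1)\ge M_0/2$. This is \eqref{alt1}.

Otherwise $u(y,s)\ge Ls^{-\alpha}$ at some point of that cylinder. Lemma \ref{back} gives a point $(\tilde x,s/2)$ with $\tilde H\ge2$ and $|\tilde x_i|\le1+Cd_i(2,\tilde H,s)\le Cd_i(1,\tilde H,t_0)$. This is \eqref{alt2}.

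(ii) \emph{Iteration.} Start from $(x^0,t^0)=(x,t)$, and apply \eqref{alt2} as long as \eqref{alt1} fails. We obtain points $(x^n,t^n)$ and numbers $H_n$, with $t^{n+1}\le t^n/2$ and $H_{n+1}\ge2H_n$. The monotonicity of $d_i$ and its homogeneity in time give
\begin{equation}\label{chain}
|x_i^n-x_i^j|\le C\sum_{l=j}^{n-1}d_i(H_j,H_n,t^l)\le C\,d_i(H_j,H_n,t^j),\qquad j\le n .
\end{equation}

Suppose that the sequence is infinite. By \eqref{chain}, the fast coordinates of $x^n$ stay bounded. Moreover, for every $j$,
\[
\limsup_n\frac{|x_i^n|^2}{\log H_n}\le Ct^j\ \ (i\text{ linear}),\qquad
\limsup_n\frac{|x_i^n|}{H_n^{\nu_i}}\le C(t^j)^{a_i}\ \ (i\text{ slow}).
\]
So both limits vanish. Corollary \ref{growth} then gives $H_n=o(H_n)$, which is absurd.

Hence \eqref{alt1} holds at some step $n$. For a small constant $c'$ and a larger $C$, it follows that $\mu(B(x^n,c'H_n,Ct))\ge(c'H_n)^\beta$. By \eqref{chain} with $j=0$, also $|x_i-x_i^n|\le d_i(c'H_0,c'H_n,Ct)$. Thus $c'H_0$ is reached at $(x,Ct)$, which is the upper bound.\hfill$\square$

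\medskip
Let $T(\mu)\in[0,\infty]$ be the supremum of the times $\tau$ for which $\W_\mu(\cdot,\tau)$ is locally bounded. Let $T^*(\mu)$ be the supremum of the times $T$ for which $\mu$ is the trace of a solution in $S_T$.

\begin{theorem}\label{exist}
For every Radon measure $\mu\ge0$,
\[
c\,T(\mu)\le T^*(\mu)\le C\,T(\mu).
\]
Moreover, $\mu$ is the trace of a solution if and only if there is $\tau>0$ such that, for every $R$ and all sufficiently large $H$,
\begin{equation}\label{adm}
\mu\big(B((y',y'',0),H,\tau)\big)<H^\beta\qquad\text{whenever }|y'|\le R,\ \ |y''|^2\le\tau\log H .
\end{equation}
\end{theorem}

\begin{proof}
The lower bound in \eqref{ghp} gives $T^*(\mu)\le CT(\mu)$. For the other inequality, let $\mu_n$ be the restriction of $\mu$ to $I_n$. The solutions $z_f$ issuing from mollifications of $\mu_n$ form a tame family, by \eqref{smooth}. So Corollary \ref{tame} provides a solution $u_n$ in $S_\infty$ with trace $\mu_n$. By \eqref{ghp}, $u_n(x,t)\le C\W_\mu(x,Ct)$. Hence $(u_n)$ is tame in $S_{T(\mu)/C}$, and a subsequence converges to a solution with trace $\mu$.

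Suppose that \eqref{adm} fails for a given $\tau$ and $R$, with $H$ arbitrarily large. Then $\sqrt H$ is reached at $((y',0,0),2\tau)$, and so $T(\mu)\le2\tau$.

Conversely, assume \eqref{adm}. Let $x$ range over a bounded set, and let $h\ge1$ be reached at $(x,c\tau)$ by means of $H$ and $y$, with $c$ small. Then $y'$ is bounded. If $H$ were large, we would have $|y''|^2\le\tau\log H$ and $B(y,H,c\tau)\subset B((y',y'',0),H,\tau)$, contrary to \eqref{adm}. So $h$ is bounded, and $T(\mu)\ge c\tau$.
\end{proof}

\noindent{\bf The condition in each regime.} If all $m_i<1$, the boxes through which $h\ge1$ can be reached near a given point lie in a fixed compact set. Hence $T(\mu)=\infty$ for every Radon measure. If all $m_i=1$, \eqref{adm} is Widder's condition of Gaussian growth. If all $m_i>1$, it reads
\[
\mu\{x:\ |x_i|<R^{m_i-1}\ \forall i\}=O\big(R^{2+N(\overline m-1)}\big)\qquad\text{as }R\to\infty .
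\]
In the mixed regime it is a Morrey condition on long thin boxes. For example, let $N=2$ and $m_1<1<m_2$. The measure $\delta_0(x_1)\otimes|x_2|^k\,dx_2$, $k\ge0$, is a trace exactly when $k\le(1+m_1)/(m_2-1)$.

\section{Uniqueness}\label{sec.uni}

\begin{theorem}\label{unique}
Assume {\rm(H1)} and {\rm(H2)}, and let $u,v$ be solutions in $S_T$ with the same trace $\mu$. Then
\begin{equation}\label{strong}
u(t)-v(t)\to0\quad\text{in }L^1_{\rm loc}(\ren)\text{ as }t\to0 .
\end{equation}
If all $m_i\le1$, or all $m_i\ge1$, then $u=v$ in $S_T$. In the remaining case, $u=v$ for $t<\min(T,\tau/C)$ whenever $\W_\mu(\cdot,\tau)$ satisfies {\rm(G)}.
\end{theorem}

The last hypothesis holds for every $\tau$ if $\sup_x\mu(x+I_1)<\infty$. Indeed, then $\mu(B(y,H,\tau))=O(H^{\gamma_+})$ as $H\to\infty$, uniformly in $y$. Since $\gamma_+<\beta$, the function $\W_\mu(\cdot,\tau)$ is bounded.

The main point is \eqref{strong}. The difference $u-v$ tends weakly to zero, so it has almost zero mean on suitable small cells. If it is not small on a cell, it takes both signs there, and the two signs must then partly cancel. The measure $\D$ of \eqref{D} records this cancellation, and it has little mass near $t=0$. We begin with one cell.

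\begin{lemma}\label{cell}
For every $\delta\in(0,1)$ there are $r,\ve\in(0,1/4)$ and $C_\delta$ with the following property. Let $u,v$ be solutions in $S_T$, $T>1$, with the same trace, and suppose that $u,v\le2t^{-\alpha}$ in $I_1\times(0,1]$. Then
\[
\int_{I_{r/2}}|u-v|(x,\ve)\,dx\le3\delta r^N+C_\delta\,\D(I_1\times(0,1)).
\]
\end{lemma}

\begin{proof}
Put $H=(\delta r^N)^{1/\beta}$, so that $\ell_i(H,\theta)=\delta^{\nu_i/\beta}\theta^{a_i}r^{1-2a_i}$. With the constants of Theorem \ref{harnack}, let $\theta=\frac12\min(c,1/C)$. Fix $r$ so small that $I_r\subset B(0,H,\theta)$. Case (b) of that theorem gives
\begin{equation}\label{spread}
\int_{I_r}u(\ve)\ge\delta r^N\quad\Longrightarrow\quad u(\cdot,\ve+\tfrac12)\ge cH\ \text{ in } I_r,
\end{equation}
and likewise for $v$. Let $\psi(x)=\zeta(x/r)$. By Lemma \ref{mass}, the masses of $u(t)$ and $v(t)$ in $I_{1/2}$ are at most $C$. Since the traces agree, the same lemma gives
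\[
\Big|\int(u-v)(\ve)\,\psi\Big|\le Cr^{-2}\ve^{\ve_0}\le\delta r^N
\]
once $\ve$ is fixed small enough.

The left side of the assertion is bounded. So, if no $C_\delta$ works, there are pairs $u_n,v_n$ with $\D_n(I_1\times(0,1))\to0$ and $\int|u_n-v_n|(\ve)\psi>3\delta r^N$. Then
\[
\int(u_n-v_n)_\pm(\ve)\,\psi\ge\delta r^N\qquad\text{for both signs.}
\]
By Lemma \ref{equi}, a subsequence converges locally uniformly in $I_1\times(0,1)$ to solutions $u,v$ with $\D=0$. There are points $x_\pm\in I_r$ with $\pm(u-v)(x_\pm,\ve)>0$.

Put $t_1=\ve+1/2$. By \eqref{spread}, both $u$ and $v$ are positive on $I_r\times\{t_1\}$. Theorem \ref{harnack}(a), applied to $u_n$ and $v_n$ with small $\theta$, also gives $u(x_+,t)>0$ and $v(x_-,t)>0$ for $\ve\le t\le t_1$.

Let $O=\{u>0,\ v>0\}$. Since $\D=0$, both $(u-v)_+$ and $(u-v)_-$ solve $e_t=\sum\partial_{ii}(A_ie)$ in $O$, with smooth positive $A_i$. So they are smooth there. By the strong maximum principle, if one of them vanishes at a point of $O$, it vanishes in a small backward cylinder with top centred at that point.

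Suppose that $(u-v)(x_+,\cdot)$ had a first zero $t_*\in(\ve,t_1]$. Then $v=u>0$ at $(x_+,t_*)$, so $(u-v)_+$ would vanish at $x_+$ slightly earlier. This is impossible. Hence $(u-v)(x_+,t_1)>0$, and in the same way $(u-v)(x_-,t_1)<0$. But the zero set of $(u-v)_+(\cdot,t_1)$ is both open and closed in $I_r$, a contradiction.
\end{proof}

\noindent{\sc Proof of Theorem \ref{unique}.} Fix closed cubes $K,K_1,K_2$, each in the interior of the next, and let $\tau>0$ be small. We need cells whose shape varies slowly and whose total mass is bounded independently of $\tau$.

(i) \emph{A slowly varying height.} Put
\[
\rho_0(x)=\max\Big\{1,\ 1_{K_1}(x)\sup_{0<s\le\tau}(s/\tau)^\alpha\max(u,v)(x,s)\Big\}.
\]
For a small constant $\omega>0$, let $\phi_i(r)=(1-\omega\nu_ir)_+^{1/\nu_i}$ if $\nu_i\ne0$, and $\phi_i(r)=e^{-\omega r}$ if $\nu_i=0$. Define
\[
\rho(x)=\sup_y\ \rho_0(y)\min_i\phi_i\Big(\frac{|x_i-y_i|}{\sqrt\tau\,\rho_0(y)^{\nu_i}}\Big),\qquad
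P_r(x)=\{y:|y_i-x_i|<r\sqrt\tau\,\rho(x)^{\nu_i}\ \forall i\}.
\]
Since $u$ and $v$ are tame, $1\le\rho_0\le\rho\le\sup\rho_0=O(\tau^{-\alpha})$. So the diameters of the cells $P_1(x)$ tend to $0$ uniformly with $\tau$.

The function $\rho^{\nu_i}/\nu_i$, or $\log\rho$ if $\nu_i=0$, is Lipschitz in $x_i$ with constant $\omega/\sqrt\tau$. Indeed, this holds for the maximum of $1$ and each term of the supremum. Changing one coordinate at a time, we can therefore fix $\omega$ so that
\begin{equation}\label{slow}
\tfrac12\rho(x)\le\rho(y)\le2\rho(x)\qquad\text{for } y\in P_1(x).
\end{equation}

(ii) \emph{The integral of $\rho$.} Let $U=(u+v)(\cdot,C_1\tau)$, with $C_1$ a large constant. Suppose that $\rho_0(y)>\lambda\ge1$. Then $u$ or $v$ satisfies (a) of Theorem \ref{harnack} at a point $(y,s)$, with $\theta=s\le\tau$ and $H=\lambda\tau^\alpha$. Hence $U\ge c\lambda$ on the box $\{|x_i-y_i|<\sqrt\tau\lambda^{\nu_i}\}$, which lies in $K_2$.

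For fixed $\lambda$ these boxes are congruent. Enlarge all of them by factors $r_i\ge1$ in the directions $i$. By passing to a maximal disjoint subfamily of the original boxes, we see that the union of the enlarged ones has measure at most
\begin{equation}\label{vit}
3^Nr_1\cdots r_N\,|\{U\ge c\lambda\}\cap K_2| .
\end{equation}

If $\rho(x)>\lambda\ge1$, there are $y$ and $j\ge0$ such that $2^j\lambda<\rho_0(y)\le2^{j+1}\lambda$ and all the $\phi_i$ in the definition of $\rho(x)$ exceed $2^{-j-1}$. Thus $|x_i-y_i|<r_i\sqrt\tau(2^j\lambda)^{\nu_i}$, where $r_i$ equals $C2^{j|\nu_i|}$, $C(1+j)$ or $C$ according as $i$ is fast, linear or slow. By \eqref{vit},
\[
|\{\rho>\lambda\}|\le C\sum_{j\ge0}(1+j)^N2^{j\gamma_-}\,|\{U\ge c2^j\lambda\}\cap K_2| .
\]
Integrate in $\lambda$ and use \eqref{gam}. This gives $\int(\rho-1)\le C\int_{K_2}U$. By Corollary \ref{tame}, $\int_{K_1}\rho\le M$ with $M$ independent of $\tau$.

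(iii) \emph{Summation.} Fix $\delta$, and take $r,\ve$ from Lemma \ref{cell}. Choose a maximal family of points $x_k\in K$ whose cells $P_{cr}(x_k)$ are disjoint. By \eqref{slow}, two cells $P_1$ that meet have comparable sides. So, for small $c$, the cells $P_{r/2}(x_k)$ cover $K$, and the cells $P_1(x_k)\subset K_1$ overlap at most $Cr^{-N}$ times. Disjointness and \eqref{slow} give
\[
\sum_kr^N\rho(x_k)\,|P_1(x_k)|\le CM .
\]
Rescale at $(x_k,0)$ with $\theta=\tau$ and $H=\rho(x_k)\tau^\alpha$, so that $H^\beta=2^{-N}\rho(x_k)|P_1(x_k)|$. By \eqref{slow} and $\rho_0\le\rho$, the rescaled solutions satisfy the hypotheses of Lemma \ref{cell}. We scale back and sum over $k$:
\[
\int_K|u-v|(x,\ve\tau)\,dx\le CM\delta+CC_\delta r^{-N}\,\D(K_1\times(0,\tau)).
\]
The measure $\D$ is finite on $K_1\times(0,t)$ for $t<T$, as one sees by testing \eqref{D} with a spatial cutoff and using Corollary \ref{tame}. So the last term tends to $0$ with $\tau$. Letting $\tau\to0$ and then $\delta\to0$ proves \eqref{strong}.

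(iv) \emph{Conclusion.} If all $m_i\le1$ or all $m_i\ge1$, then (G) always holds. In the remaining case, \eqref{ghp} shows that $u(\cdot,t)$ and $v(\cdot,t)$ satisfy (G) in the stated time interval. Apply Lemma \ref{PL}(i), and then exchange $u$ and $v$.\hfill$\square$

\section{Some consequences}\label{sec.con}

\noindent{\bf 1. The fast diffusion range.} The following statement answers the questions on locally finite data and on universal bounds for $u_t$ raised in \cite{V}.

\begin{corollary}
Let all $m_i<1$ and $\overline m>m_c$. For every $T\in(0,\infty]$, the trace is a bijection from the solutions in $S_T$ onto the nonnegative Radon measures on $\ren$. Vague convergence of traces implies locally uniform convergence of solutions. Every nonzero solution is positive and smooth, and
\[
|u_t|\le C\,\frac ut,\qquad \big|\partial_{x_i}u^{(m_i-1)/2}\big|\le\frac C{\sqrt t}.
\]
\end{corollary}

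\begin{proof}
The bijection follows from Theorems \ref{exist} and \ref{unique}. If the traces converge vaguely, the solutions form a tame family by \eqref{ghp}. They converge by Corollary \ref{tame} and uniqueness. If $\mu\ne0$, then $\W_\mu>0$ everywhere, so $u>0$.

For the estimates, rescale to $u(0,1)=1$. Let $t,\tilde t\in[1/2,1]$, $u(x,t)\ge\lambda$ and $|\tilde x_i-x_i|\le\lambda^{\nu_i}$. The upper bound in \eqref{ghp} gives $\mu\{y:|y_i-\tilde x_i|<C\lambda^{\nu_i}\ \forall i\}\ge c\lambda^\beta$. Since all $\nu_i<0$, this box lies in $B(\tilde x,c'\lambda,c\tilde t)$ for small $c'$. The lower bound then gives $u(\tilde x,\tilde t)\ge c_2\lambda$.

Take first $(x,t,\lambda)=(0,1,1)$, and then $(\tilde x,\tilde t,\lambda)=(0,1,2/c_2)$. We find $c_2\le u\le2/c_2$ in a fixed cylinder $I_c\times[1/2,1]$. Interior estimates now bound the derivatives at $(0,1)$.
\end{proof}

\noindent{\bf 2. The partition formula in all regimes.}

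\begin{corollary}
Under {\rm(H1)} and {\rm(H2)} there is exactly one solution $U_M$ in $S_\infty$ with trace $M\delta_0$. It is self-similar, and $c\,\Gamma_M(x,ct)\le U_M(x,t)\le C\,\Gamma_M(x,Ct)$, where
\[
\Gamma_M=\min\Big\{M^{1/\beta}t^{-\alpha}e^{-|x''|^2/t},\ \min_{i\ \rm fast}\Big(\frac t{x_i^2}\Big)^{\frac1{1-m_i}}\Big\}\prod_{j\ \rm slow}1_{\{|x_j|\le M^{\nu_j/\beta}t^{a_j}\}} .
\]
\end{corollary}

\begin{proof}
Existence and uniqueness follow from Theorems \ref{exist} and \ref{unique}, and self-similarity follows from uniqueness. Put $H=M^{1/\beta}$. A number $h\le H$ is reached at $(x,t)$ if $|x_i|\le d_i(h,H,t)$ for all $i$. Conversely, if $h$ is reached, then $h\le H$ and $|x_i|\le2d_i(h,H,t)$. Solve these inequalities for $h$ and use \eqref{ghp}.
\end{proof}

When all directions are fast, letting $M\to\infty$ gives back the estimate of \cite{V} for the VSS.

\medskip
\noindent{\bf 3. The positivity set.}

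\begin{corollary}
For every solution and every time, the set $\{x:u(x,t)>0\}$ is invariant under translations in the fast and linear directions.
\end{corollary}

\begin{proof}
If $u(y,t)>0$, then $u(y,s)>0$ for some $s<t$. Apply Theorem \ref{harnack}(a) with $\theta$ small. In the fast and linear directions, $d_i\to\infty$ as $h\to0$.
\end{proof}

\section{Historical notes and references}\label{sec.hist}

\noindent$\bullet$ The linear theory is due to Widder \cite{W} and Aronson \cite{A}. For $m>1$, traces and their growth were found by Aronson and Caffarelli \cite{AC}, and optimal existence by B\'enilan, Crandall and Pierre \cite{BCP}. Uniqueness is due to Pierre \cite{P} for finite measures and to Dahlberg and Kenig \cite{DK1} in general. For fast diffusion see \cite{HP,DK2}. Pierre's argument passes to Newtonian potentials, a step that has no evident counterpart when the $m_i$ differ.

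\smallskip
\noindent$\bullet$ For \eqref{eq}, Song and Jian \cite{SJ} constructed fundamental solutions, and Henriques \cite{He} studied continuity. The closest works are \cite{V,FVV1,FVV2,FVV3}. They treat integrable data, and they prove uniqueness of fundamental solutions among self-similar ones. In the mixed regime, \cite{FVV3} assumes $\min_im_i\ge m_c$ for continuity, and proves infinite propagation along fast and linear directions for $N=2,3$. Neither restriction is needed here. For anisotropic equations of $p$-Laplacian type, Degtyarev and Tedeev \cite{DT} treated growing data. The lack of a matching necessary condition was pointed out in \cite{DMV}.

\smallskip
\noindent$\bullet$ For isotropic fast diffusion, upper and lower bounds in terms of the local initial mass are in \cite{HP,BV}. The data that obey the Barenblatt form of the GHP are characterized in \cite{BS}. An elliptic analogue of \eqref{ghp} is the Wolff potential estimate of Kilpel\"ainen and Mal\'y \cite{KM}.

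\smallskip
\noindent$\bullet$ Several of our tools adapt known ones. Lemma \ref{kato} is an elementary case of the entropy theory of \cite{CP}, and Lemma \ref{equi} follows De Giorgi's method. Lemma \ref{zf} follows the construction in \cite{FVV1}. Lemmas \ref{mass} and \ref{PL} combine the cutoffs of \cite{HP,V,FVV3} with weights in the style of \cite{BCP}. The route to \eqref{core}, by a Krylov--Safonov selection of points and comparison with a spreading solution, is DiBenedetto's \cite{DB}. Ciani, Mosconi and Vespri \cite{CMV} carried it out for the slow anisotropic $p$-Laplacian. Solutions with quadric level sets occur in Tod's work on the Toda equation \cite{T}. Section \ref{sec.uni} uses slowly varying metrics in the sense of \cite[Section 1.4]{Ho}. Lemma \ref{cell} is a local form of the strict $L^1$ contraction that \cite{FVV1} uses for self-similar solutions.

\section{Comments and open problems}

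\noindent{\bf The range of exponents.} Condition (H1) cannot be dropped in the fast range, by the argument of Brezis and Friedman \cite{BF}. Suppose that all $m_i<1$, that $\beta\le0$, and that $u$ has trace $\delta_0$. Test \eqref{eq} with a cutoff of $B_H=B(0,H,1)=\{|x_i|<H^{\nu_i}\}$. This gives
\[
1\le\int_{B_H}u(t)+C\sum_iH^{\beta(1-m_i)}\int_0^t\Big(\int_{B_H}u(s)\Big)^{m_i}ds .
\]
The right side tends to $0$ as $H\to\infty$, a contradiction. We do not characterize the traces when (H1) or (H2) fails.

\smallskip
\noindent{\bf Uniqueness in the mixed regime.} Theorems \ref{GHP} and \ref{exist}, and the local statement \eqref{strong}, hold without restriction. Condition (G) serves only to prevent a difference of solutions from entering through $|x'|=\infty$. It is open whether this can happen for traces that violate (G).

\smallskip
\noindent{\bf Infinite values.} Our solutions are finite everywhere. It remains to extend the classification to traces that are infinite on a closed set, as Chasseigne and V\'azquez \cite{ChV} did in the isotropic case.

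\end{document}
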